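\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Central values of Artin $L$-functions of type $D_n$]
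{On central values of Artin $L$-functions attached to Weyl groups of type $D_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Serre predicts that the $L$-function of an irreducible orthogonal Artin representation over $\BQ$ does not vanish at $s=\frac12$. For most finite groups it is not known that this happens infinitely often. We prove, for every $n\geq4$, that infinitely many $n$-dimensional Artin representations over $\BQ$ with image the Weyl group $W(D_n)$ have nonzero central value. The image of complex conjugation may be prescribed. The proof uses the Fourier coefficients of the theta representation of the double cover of $\GL_{2n}$ to transport non-vanishing from a sum of quadratic characters to an irreducible representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $W(B_n)=\{\pm1\}^n\rtimes S_n$ be the group of $n\times n$ signed permutation matrices, and let $W(D_n)$ be the subgroup of matrices with an even number of entries equal to $-1$. These are the Weyl groups of $\SO_{2n+1}$ and $\SO_{2n}$ in their reflection representations. Let $F$ be a number field, with ring of adeles $\BA$ and absolute Galois group $\Gamma_F$.

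This paper concerns the central values of the Artin $L$-functions of homomorphisms $\Gamma_F\to W(D_n)$. We begin by describing these $L$-functions. We then recall the conjecture which governs their central values and the earlier work on it, and explain what is proved here.

\subsection{Artin representations of type $D_n$}
By a \emph{pair of degree $n$} over $F$, or over a completion of $F$, we mean an \'etale algebra $K$ of degree $n$ together with an element $\gamma\in K^\times$ whose norm is a square. Two pairs $(K,\gamma)$ and $(K',\gamma')$ are \emph{equivalent} if some isomorphism $K\to K'$ takes $\gamma$ to $\gamma'$ times a square.

Let $\gamma_1,\dots,\gamma_n$ be the conjugates of $\gamma$. The action of $\Gamma_F$ on the roots $\pm\sqrt{\gamma_i}$, indexed by the embeddings of $K$, gives a homomorphism $\rho_{K,\gamma}\colon\Gamma_F\to W(B_n)$. Its image lies in $W(D_n)$, because $\prod_i\sqrt{\gamma_i}\in F$. Let $\chi_\gamma$ be the character $t\mapsto(\gamma,t)_K$ of $K^\times\backslash\BA_K^\times$ given by the quadratic Hilbert symbol. Then
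$$
L(s,\rho_{K,\gamma})=L(s,\chi_\gamma),
$$
where the right side is a product of Hecke $L$-functions, one for each field factor of $K$. We omit archimedean factors throughout. If $n\geq4$ and the image is all of $W(D_n)$, then $K$ is a field whose normal closure has group $S_n$, the representation $\rho_{K,\gamma}$ is irreducible, and its $L$-function is the entire function $\zeta_{K(\sqrt\gamma)}(s)/\zeta_K(s)$. In particular its root number is $+1$.

\subsection{A conjecture on the central values}
The following conjecture is due to Serre; see \cite[Conjecture 8.24.1]{Go96} and the introduction of \cite{SST}.

\begin{conj}\label{serre}
Let $\rho$ be an irreducible Artin representation of $\Gamma_\BQ$. Then $L(\frac12,\rho)=0$ if and only if $\rho$ is self-dual with root number $-1$.
\end{conj}

A first problem raised by Conjecture \ref{serre} is to show, for a given irreducible finite linear group, that infinitely many $\rho$ with this image satisfy $L(\frac12,\rho)\neq0$. For quadratic characters this was done by Jutila \cite{Ju81}, and Soundararajan \cite{So00} obtained a positive proportion. Cubic Dirichlet characters were treated by Baier and Young \cite{BY10}. For Hecke characters of fixed order over a fixed field containing enough roots of unity, see Friedberg, Hoffstein and Lieman \cite{FHL03} and the recent work of Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP}. Shankar, S\"odergren and Templier \cite{SST} settled the case of the two-dimensional representation of $S_3$, using the parametrization of cubic rings by binary cubic forms.

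These results rest on averages of $L$-values over a family. For a wreath product such as $W(B_n)$, one may fix $K$ and average over all its quadratic characters. For $W(D_n)$ the condition on the norm gets in the way. Over a fixed $K$, the conductor of $\chi_\gamma$ has square norm up to a bounded factor, so only $O(X^{1/2+\epsilon})$ of the quadratic characters with conductor of norm at most $X$ remain. For even $n$ one could instead twist a single $\rho$ by quadratic Dirichlet characters, but this leads to quadratic twists of an orthogonal $L$-function of degree $n\geq4$. As far as we know, the problem has been open for $W(D_n)$ for every $n\geq4$. (The group $W(D_4)$ has order $192$. It should not be confused with the dihedral group $W(B_2)$ of order $8$, which is often denoted by $D_4$.)

\subsection{The objective of this paper}
We solve this problem for $W(D_n)$, for all $n\geq4$. The result is unconditional. It is also qualitative: we do not count the representations by conductor.

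We do not evaluate a moment. Instead we prove a local-global principle: if $L(s_0,\chi_\gamma)\neq0$ for one pair, which may be reducible, then the same is true for pairs with prescribed splitting at auxiliary places. To do so we restrict a theta function on the double cover of $\GL_{2n}$ to the diagonal $\GL_n$, and integrate it against a mirabolic Eisenstein series. The Fourier expansion of the theta function writes this integral as a sum over matrices $\gamma$ of square determinant, and the term of $\gamma$ is a multiple of $L(s,\chi_\gamma)$. The integral is invariant under a unipotent subgroup which commutes with $\GL_n$. At a finite place, and near $\gamma=1$, this subgroup acts essentially by the Fourier transform on $\Mat_n$, and so it mixes the different types of maximal tori.

Several ingredients come from earlier work. The theta representation is the residual representation of Kazhdan and Patterson \cite{KP84}. The Fourier coefficient that we use is its metaplectic Shalika coefficient, studied by Kaplan \cite{K17}, Frahm and Kaplan \cite{FK19}, and Cai \cite{C19}. Integrating a kernel against a mirabolic Eisenstein series, so as to obtain $L$-functions of extensions of degree $n$, is the idea of Jacquet and Zagier \cite{JZ87}. It was developed for $\GL_n$ by Yang \cite{Y} and for its Lie algebra by Cheng \cite{Ch}. The passage from local properties of a representation to the non-vanishing of its global Fourier coefficients is familiar on the metaplectic cover of $\GL_2$; see \cite{GPS80}.

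The results are stated in Section 2. Section 3 contains two lemmas on local orbital integrals. In Section 4 we study the Fourier coefficients of the theta representation, and in Section 5 we prove the local-global principle.

\section{The Main Results}

\begin{thm}\label{main1}
Let $n\geq4$, and let $\iota\in W(D_n)$ satisfy $\iota^2=1$. There are infinitely many number fields $K$ of degree $n$ over $\BQ$, each with an element $\gamma\in K^\times$ of square norm, such that
\begin{enumerate}
\item $\rho_{K,\gamma}\colon\Gamma_\BQ\to W(D_n)$ is surjective;
\item the image of complex conjugation is conjugate to $\iota$ in $W(B_n)$;
\item $L(\frac12,\rho_{K,\gamma})\neq0$.
\end{enumerate}
The same holds with $\frac12$ replaced by any $s_0$ with $0<\re s_0<1$ which is not a zero of the Dedekind zeta function of $\BQ(\sqrt{-1},\sqrt2)$. This includes every real $s_0\in(0,1)$.
\end{thm}

We deduce this from the following principle, which holds over every number field. An unramified \'etale algebra over $F_v$ has \emph{type} $[n_1\cdots n_l]$ if its field factors have degrees $n_1,\dots,n_l$.

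\begin{thm}\label{main2}
Let $n\geq2$ and $0<\re s_0<1$. Let $(K_0,\gamma_0)$ be a pair of degree $n$ over $F$ with $L(s_0,\chi_{\gamma_0})\neq0$. Let $S$ and $V$ be disjoint finite sets of places of $F$, with $S$ containing the archimedean ones. Assume that each $v\in V$ has residue characteristic greater than $n$, that $K_0\otimes F_v\cong F_v^n$, and that $\gamma_0$ is a square in $K_0\otimes F_v$. For each $v\in V$ choose a partition $\underline p_v$ of $n$, with $\underline p_v=[n]$ for at least one $v$.

Then there is a pair $(K,\gamma)$ of degree $n$ over $F$ such that
\begin{enumerate}
\item $(K,\gamma)$ is equivalent to $(K_0,\gamma_0)$ over $F_v$ for all $v\in S$;
\item $K\otimes F_v$ is unramified of type $\underline p_v$ for all $v\in V$;
\item $L(s_0,\chi_\gamma)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main1}, assuming Theorem \ref{main2}]
The zeta function of $\BQ(\sqrt{-1},\sqrt2)$ is the product of $\zeta(s)$ and the $L$-functions of the three nontrivial Dirichlet characters modulo $8$. On $1,3,5,7$ these characters have signs $(+,-,+,-)$, $(+,+,-,-)$ and $(+,-,-,+)$. For $s>0$ the function $x^{-s}$ is decreasing and convex, so the three series are positive, as one sees by grouping the terms in periods. Since $\zeta(s)<0$ on $(0,1)$, the last sentence of the theorem follows.

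In $W(B_n)$, the element $\iota$ is conjugate to the product of $r_2$ disjoint transpositions and a sign change in $2j$ of the remaining $r_1=n-2r_2$ coordinates. Put
$$
K_0=\BQ^{r_1}\times\BQ(\sqrt{-1})^{r_2}.
$$
Start with the element of $K_0$ which has $2j$ rational components equal to $-1$ and all other components equal to $1$. If $r_1\geq2$, multiply two rational components by $2$. Otherwise multiply one component in $\BQ(\sqrt{-1})$ by $2$. Call the result $\gamma_0$. Its norm is a square, and $L(s,\chi_{\gamma_0})$ is a product of copies of the four functions above. Hence $L(s_0,\chi_{\gamma_0})\neq0$. Over $\BQ_5$ the algebra $K_0$ splits, two components of $\gamma_0$ lie in the square class of the non-square $2$, and the others are squares.

Apply Theorem \ref{main2} with $S=\{\infty,5\}$, with $V$ a set of three primes $p_1,p_2,p_3>n$ congruent to $1$ modulo $8$, and with the partitions $[n]$, $[(n-1)\,1]$ and $[2\,1^{n-2}]$. The resulting pair satisfies (2) and (3). The image of $\rho_{K,\gamma}$ in $S_n$ is doubly transitive and contains a transposition, so it is $S_n$. The decomposition group at $5$ supplies a sign change in exactly two coordinates. Its conjugates under the image generate all even sign changes, which proves (1).

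Finally, given finitely many fields $K$ obtained in this way, we may choose $p_1$ to split completely in all of them. It is inert in the new field, which is therefore different from the previous ones.
\end{proof}

The rest of the paper is devoted to the proof of Theorem \ref{main2}. We write $G=\GL_n$ and $M=\Mat_n$, acting on the right on row vectors. A matrix $X$ over a field $k$ is \emph{regular} if its characteristic polynomial is separable, and \emph{elliptic} if this polynomial is moreover irreducible. A vector $e$ is \emph{cyclic} for $X$ if $e\,k[X]=k^n$.

\section{Two basic lemmas}

In this section $k$ is a $p$-adic field with $p>n\geq2$. It has ring of integers $\CO$, uniformizer $\varpi$ and residue field $\BF_q$. Let $\psi$ be a character of $k$ which is trivial on $\CO$ but not on $\varpi^{-1}\CO$. We give $G(\CO)$, $M(\CO)$ and $\CO^n$ volume $1$, and for $\Phi\in C_c^\infty(M(k))$ we put
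$$
\wh\Phi(X)=\int_{M(k)}\Phi(B)\psi(\tr XB)\,dB.
$$
For a regular $X$ and a cyclic vector $e$, define
\begin{equation}\label{J}
J(X,e,\Phi,s)=\int_{G(k)}\Phi(g^{-1}Xg)\one_{\CO^n}(eg)|\det g|^s\,dg.
\end{equation}
The function $g\mapsto\Phi(g^{-1}Xg)$ has compact support modulo the torus $k[X]^\times$. Hence \eqref{J} is a finite sum of Tate integrals, and it converges absolutely and is holomorphic for $\re s>0$. The compactness is uniform when $X$ ranges over a compact set of regular elements of a fixed algebra $k[X_0]$, so $J$ is locally constant in such $X$. For $t\in k[X]^\times$ we have
\begin{equation}\label{et}
J(X,et,\Phi,s)=|\det t|^{-s}J(X,e,\Phi,s).
\end{equation}
Thus the vanishing of $J$ depends neither on $e$ nor on the choice of $X$ in its conjugacy class.

We use two kinds of test functions. For $Y\in M(\CO)$ with regular reduction $\bar Y$, let $\Phi_Y$ be the characteristic function of $\varpi^{-1}Y+M(\CO)$. If $X$ lies in its support, then $k[X]$ is unramified, and its type is the factorization type of the characteristic polynomial of $\bar Y$. Every type occurs. Indeed, the generators of $\BF_{q^d}$ over $\BF_q$ form a nonempty set stable under translation by $\BF_q$, so there are at least $q/d>n/d$ monic irreducible polynomials of degree $d$. Secondly, let $\CE$ be the set of $X\in M(\CO)$ whose characteristic polynomial is an Eisenstein polynomial. It is compact and open, and $\CE=-\CE$.

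\begin{lem}\label{lem1}
For $X\in\CE$ and $\re s>0$ we have $J(X,e,\wh\Phi_Y,s)\neq0$. More precisely, there is a constant $\kappa_Y\neq0$ such that
$$
J(X,e,\wh\Phi_Y,s)=\kappa_Y(1-q^{-s})^{-1}
$$
whenever $X\in\CE$ and $e\,\CO[X]=\CO^n$.
\end{lem}

\begin{proof}
We have $\wh\Phi_Y(X)=\psi(\varpi^{-1}\tr XY)\one_{M(\CO)}(X)$. The ring $\CO[X]$ is a discrete valuation ring with uniformizer $X$. Hence a vector $e$ as in the statement exists, the reduction of $X$ is a nilpotent matrix with one Jordan block, and $g^{-1}Xg$ is integral exactly when $g\in X^jG(\CO)$ for some integer $j$. For such $g$, the vector $eg$ is integral exactly when $j\geq0$. This gives the formula, where $\kappa_Y$ is a positive multiple of
$$
\Sigma=\sum_{Z}\bar\psi(\tr NZ).
$$
Here $\bar\psi$ is the character of $\BF_q$ induced by $\psi(\varpi^{-1}\,\cdot)$, the matrix $N$ is the upper triangular nilpotent Jordan block, and $Z=(z_{ij})$ runs over the matrices in $M(\BF_q)$ with the same characteristic polynomial $f$ as $\bar Y$. This is one of the trigonometric sums of Springer \cite{Sp76}. We evaluate it directly.

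If $N'$ has nonzero entries only above the first superdiagonal, then $N+N'$ is conjugate to $N$. Averaging over $N'$ restricts the sum to those $Z$ with $z_{ij}=0$ for $i>j+1$, and the summand is $\bar\psi(\sum_iz_{i+1,i})$. Fix the subdiagonal entries. Their zeros make $Z$ block upper triangular, with diagonal blocks of sizes $n_1,\dots,n_l$. In each diagonal block, the last column is determined uniquely by the other columns and by the characteristic polynomial of the block, which can be any monic polynomial of degree $n_i$. So the number of $Z$ with the given subdiagonal is $q^{n(n-1)/2}$ times the number of factorizations $f=f_1\cdots f_l$ into monic polynomials with $\deg f_i=n_i$. Summing $\bar\psi$ over the $n-l$ nonzero subdiagonal entries gives $(-1)^{n-l}$. Therefore
$$
\Sigma=(-1)^nq^{n(n-1)/2}\sum_{l\geq1}\ \sum_{\substack{f=f_1\cdots f_l\\ \deg f_i>0}}(-1)^l=(-1)^nq^{n(n-1)/2}\mu(f),
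$$
where $\mu$ is the M\"obius function of $\BF_q[x]$. Since $f$ is squarefree, $\Sigma\neq0$.
\end{proof}

The second lemma goes in the opposite direction. Its proof uses a twisted form of the symmetry in Waldspurger's local trace formula for Lie algebras \cite{Wa95}; compare also \cite{Z14}.

\begin{lem}\label{lem2}
Let $0<\re s<1$. There is a nonempty open set of regular diagonal matrices $X$ for which $J(X,e,\wh\one_\CE,s)\neq0$.
\end{lem}

\begin{proof}
Put $c_s(g)=|\det g|^s\int_{\CO^n}\one_{\CO^n}(eg)\,de$. This function is bi-invariant under $G(\CO)$, and $c_s(g^{-1})=c_{1-s}(g)$. For regular $X$ almost every vector is cyclic, and we set
$$
\CJ(X,\Phi,s)=\int_{G(k)}\Phi(g^{-1}Xg)c_s(g)\,dg=\int_{\CO^n}J(X,e,\Phi,s)\,de.
$$
By \eqref{et} this converges absolutely for $0<\re s<1$. For $X\in\CE$, Lemma \ref{lem1} and \eqref{et} give
\begin{equation}\label{CJ}
\CJ(X,\wh\Phi_Y,s)=\frac{\kappa_Y(1-q^{-1})}{(1-q^{-s})(1-q^{s-1})}.
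\end{equation}

Take $Y$ diagonal, with entries distinct modulo $\varpi$. The Fourier transform commutes with conjugation, so for every $g$ we have
$$
\int_{M(k)}\Phi_Y(X)\wh\one_\CE(g^{-1}Xg)\,dX=\int_\CE\wh\Phi_Y(gXg^{-1})\,dX.
$$
Multiply by $c_s(g)$, integrate over $g$, and replace $g$ by $g^{-1}$ on the right. We obtain
\begin{equation}\label{sym}
\int_{M(k)}\Phi_Y(X)\CJ(X,\wh\one_\CE,s)\,dX=\int_\CE\CJ(X,\wh\Phi_Y,1-s)\,dX.
\end{equation}
Both double integrals converge absolutely. On the right this follows from the computation of \eqref{CJ}, applied to $|\wh\Phi_Y|=\one_{M(\CO)}$. On the left, Hensel's lemma shows that each $X\in\supp\Phi_Y$ is $G(\CO)$-conjugate to a diagonal element of $\supp\Phi_Y$. These form a compact set of regular diagonal matrices, on which $\CJ(X,|\wh\one_\CE|,\re s)$ is bounded.

By \eqref{CJ} the right side of \eqref{sym} is nonzero. Hence $J(X,e,\wh\one_\CE,s)\neq0$ for some regular diagonal $X$, and so for all diagonal matrices near it.
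\end{proof}

\section{Fourier coefficients of the theta representation}

Fix a nontrivial character $\psi$ of $F\backslash\BA$. In $\GL_{2n}$ we write
$$
u(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\quad
\bar u(b)=\begin{pmatrix}1&\\b&1\end{pmatrix},\quad
m(x)=\begin{pmatrix}x&\\&1\end{pmatrix},\quad
\Delta(g)=\begin{pmatrix}g&\\&g\end{pmatrix},
$$
for $b\in M$ and $x,g\in G$. Let $\wt\GL_{2n}(\BA)$ be the untwisted double cover of \cite{KP84}. It splits over $\GL_{2n}(F)$. It also splits over $u(M)$ and $\bar u(M)$, locally and adelically. Since these groups are divisible, their splittings are unique, and hence are compatible with conjugation and with the rational splitting. We use them without further mention.

Let $\Theta\cong\otimes_v\Theta_v$ be a theta representation of $\wt\GL_{2n}(\BA)$ with unitary central character. It is an irreducible representation generated by residues of Borel Eisenstein series \cite[Chapter II]{KP84}. We work with its smooth vectors, which are functions of uniform moderate growth, and we write $h\theta$ for the right translate of $\theta$ by $h$. For $\gamma\in M(F)$ put
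$$
a_\gamma(\theta)=\int_{M(F)\backslash M(\BA)}\theta(u(b))\psi(-\tr\gamma b)\,db,\qquad\Lambda=a_1.
$$
Then $\theta(1)=\sum_\gamma a_\gamma(\theta)$, the sum converges absolutely, and $a_\gamma(\theta)=\Lambda(m(\gamma)\theta)$ for invertible $\gamma$. We need three known facts.

\begin{thm}\label{known}
\begin{enumerate}
\item \textup{(\cite[Theorem 1.2]{C19})} The representation $\Theta$ has a nonzero Fourier coefficient attached to the partition $[2^n]$; that is, $\Lambda\neq0$.
\item \textup{(\cite[Theorem 1.2]{K17})} For finite $v$, the linear forms $\Lambda_v$ on $\Theta_v$ which satisfy $\Lambda_v(u(b)\xi)=\psi_v(\tr b)\Lambda_v(\xi)$ form a space of dimension one.
\item \textup{(\cite[Proposition 0.1.5]{KP84})} Let $A\subset\Mat_{2n}(F_v)$ be an \'etale subalgebra of degree $2n$. For $x,y\in A^\times$, the commutator of lifts of $x$ and $y$ is the product of quadratic Hilbert symbols $(x,y)_A(\det x,\det y)_{F_v}$.
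\end{enumerate}
\end{thm}

\subsection{The action of $\GL_n$}
Let $\wt\Delta$ be the preimage of $\Delta(G(\BA))$. The line $\BC\Lambda$ is preserved by $\Delta(G(F))$ and, by Theorem \ref{known}(2), by the local component of $\wt\Delta$ at each finite place. By weak approximation these groups generate a dense subgroup of $\wt\Delta$. Since $h\mapsto\Lambda(h\theta)$ is continuous, there is a continuous genuine character $\nu$ of $\wt\Delta$, trivial on $\Delta(G(F))$, with $\Lambda(h\theta)=\nu(h)\Lambda(\theta)$ for $h\in\wt\Delta$. We let $G(\BA)$ act on $\Theta$ by
$$
g\cdot\theta=\nu(h)^{-1}h\theta,\qquad h\text{ a lift of }\Delta(g).
$$
The same formula defines the local actions. For $\delta\in G(F)$, a change of variables gives
\begin{equation}\label{conj}
a_\gamma(\delta\cdot\theta)=a_{\delta^{-1}\gamma\delta}(\theta).
\end{equation}
Let $\gamma$ be regular and invertible, and put $K=F[\gamma]$. Apply Theorem \ref{known}(3) at every place to the elements $(\gamma,1)$ and $(t,t)$ of $K\times K$. As $\det\Delta(t)$ is a square, we get
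\begin{equation}\label{equiv}
a_\gamma(t\cdot\theta)=\chi_\gamma(t)a_\gamma(\theta),\qquad t\in\BA_K^\times.
\end{equation}

For any place $v$ and $\beta\in C_c^\infty(M(F_v))$, write $\beta(x)=\int\check\beta(b)\psi_v(\tr xb)\,db$, and define $\beta*\theta=\int\check\beta(b)\,u(b)\theta\,db$. We use the same notation on $\Theta_v$, and for finitely many places at once. Since $\Delta(g)u(b)=u(gbg^{-1})\Delta(g)$, we have
\begin{equation}\label{cut}
a_\gamma(g\cdot(\beta*\theta))=\beta(g_v^{-1}\gamma g_v)\,a_\gamma(g\cdot\theta)
\end{equation}
for all $\gamma\in M(F)$. For the same reason, if $v$ is finite and $\theta$ is fixed by $u(L)$ for a lattice $L\subset M(F_v)$ with dual lattice $L^*$, then
\begin{equation}\label{lattice}
a_\gamma(g\cdot\theta)=0\quad\text{unless}\quad g_v^{-1}\gamma g_v\in L^*.
\end{equation}

\subsection{The global integral}
Let $Z$ be the center of $G$. The lifts of $\Delta(z^2)$, for $z\in\BA^\times$, are central in the cover. They act on $\Theta$ by scalars, which must be given by $\nu$, so $z^2\cdot\theta=\theta$. Give the compact group $C=\BA^\times/F^\times\BA^{\times2}$ volume $1$, and put
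$$
k_\theta(g)=\int_C(zg\cdot\theta)(1)\,dz.
$$
This is a function on $Z(\BA)G(F)\backslash G(\BA)$. For a scalar $c\in F$, the rational element $\bar u(c)$ commutes with $\wt\Delta$. Hence
\begin{equation}\label{inv}
k_{\bar u(c)\theta}=k_\theta,\qquad c\in F.
\end{equation}
Suppose that $a_\gamma(g\cdot\theta)=0$ for all $g$ unless $\gamma$ is regular and invertible. Since $\chi_\gamma(z)=(\det\gamma,z)_F$ for $z\in\BA^\times$, formula \eqref{equiv} then gives
\begin{equation}\label{kernel}
k_\theta(g)=\sum_{\det\gamma\in F^{\times2}}a_\gamma(g\cdot\theta).
\end{equation}
We call $\theta$ \emph{elliptic} if $a_\gamma(g\cdot\theta)=0$ for all $g$ unless $\gamma$ is elliptic over $F$.

\begin{lem}\label{decay}
For every $\theta\in\Theta$, the sum of $|a_\gamma(g\cdot\theta)|$ over the elliptic $\gamma\in M(F)$ is a rapidly decreasing function on $Z(\BA)G(F)\backslash G(\BA)$.
\end{lem}

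\begin{proof}
The invariance follows from \eqref{conj} and \eqref{equiv}. By reduction theory we may take $g=y\omega$, where $\omega$ lies in a fixed compact set and $y=\diag(y_1,\dots,y_n)$ has positive real entries, embedded diagonally at the archimedean places, with $\det y=1$ and $y_i/y_{i+1}\gg1$. The vectors $\omega\cdot\theta$ form a bounded family of fixed level. By \eqref{lattice}, only the $\gamma$ in a fixed lattice of $M(F)$ contribute. Differentiating $\omega\cdot\theta$ along $u(M(F_\infty))$ multiplies $a_\gamma(y\omega\cdot\theta)$ by a linear form in $y^{-1}\gamma y$, and every real linear form arises in this way up to a constant factor. So uniform moderate growth gives
$$
|a_\gamma(g\cdot\theta)|\ll_N\|y\|^A(1+\|y^{-1}\gamma y\|)^{-N}
$$
for every $N$, with $A$ independent of $N$.

An elliptic $\gamma$ is not block upper triangular. Thus for each $i<n$ it has a nonzero entry $\gamma_{jl}$ with $l\leq i<j$, and the corresponding entry $\gamma_{jl}y_l/y_j$ of $y^{-1}\gamma y$ has size $\gg y_i/y_{i+1}$. Hence $\|y^{-1}\gamma y\|\gg\|y\|^\delta$ for some $\delta>0$. We also have $\|y^{-1}\gamma y\|\gg\|y\|^{-2}\|\gamma\|$. Together these bounds show that the sum is $O(\|y\|^{-N})$ for every $N$.
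\end{proof}

For a Schwartz function $\phi$ on $\BA^n$, the mirabolic Eisenstein series is
$$
E(g,\phi,s)=|\det g|^s\int_{F^\times\backslash\BA^\times}\sum_{e\in F^n-\{0\}}\phi(zeg)|z|^{ns}\,d^\times z.
$$
It converges absolutely for $\re s>1$, continues holomorphically to $s\neq0,1$, and has moderate growth in $g$, locally uniformly in $s$ \cite[Section 4]{JS81}. Whenever $k_\theta$ is rapidly decreasing, we put
$$
I(\theta,\phi,s)=\int_{Z(\BA)G(F)\backslash G(\BA)}k_\theta(g)E(g,\phi,s)\,dg.
$$
For arbitrary $\theta$, and an elliptic $\gamma$ of square determinant, we put $K=F[\gamma]$ and
$$
I_\gamma(\theta,\phi,s)=\int_{Z(\BA)K^\times\backslash G(\BA)}a_\gamma(g\cdot\theta)E(g,\phi,s)\,dg.
$$
By Lemma \ref{decay}, these integrals converge absolutely and are holomorphic for $s\neq0,1$, and $\sum_\gamma|I_\gamma(\theta,\phi,s)|<\infty$. Here and below the sum runs over the elliptic conjugacy classes of square determinant. If $\theta$ is elliptic, then \eqref{conj} and \eqref{kernel} give
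\begin{equation}\label{expand}
I(\theta,\phi,s)=\sum_\gamma I_\gamma(\theta,\phi,s).
\end{equation}

\begin{lem}\label{hecke}
Let $\gamma$ be elliptic of square determinant, and let $e\in F^n$ be nonzero.
\begin{enumerate}
\item For $\re s>1$ we have, with absolute convergence,
$$
I_\gamma(\theta,\phi,s)=\int_{G(\BA)}a_\gamma(g\cdot\theta)\phi(eg)|\det g|^s\,dg.
$$
\item If $0<\re s_0<1$ and $L(s_0,\chi_\gamma)=0$, then $I_\gamma(\theta,\phi,s_0)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $K^\times$ acts simply transitively on $F^n-\{0\}$, so unfolding the Eisenstein series gives (1). By \eqref{equiv}, the integral $I_\gamma$ has the inner integral
$$
\int_{\BA^\times K^\times\backslash\BA_K^\times}\chi_\gamma(t)E(tg,\phi,s)\,dt.
$$
For $\re s>1$ the same unfolding gives Hecke's formula: this is the Tate integral $|\det g|^s\int_{\BA_K^\times}\phi(etg)\chi_\gamma(t)|t|_K^s\,dt$. It is therefore $L(s,\chi_\gamma)$ times a function holomorphic for $\re s>0$, which proves (2).
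\end{proof}

\subsection{The local action of $\bar u(c)$}
Let $v$ be a finite place such that $k=F_v$ and $\psi_v$ are as in Section 3, and fix $\Lambda_v\neq0$ as in Theorem \ref{known}(2). We write $\psi$ for $\psi_v$. As $p$ is odd, the cover splits uniquely over every pro-$p$ subgroup. In particular a topologically unipotent element has a unique topologically unipotent lift, and taking this lift commutes with conjugation. For topologically unipotent $x\in G(k)$, we use this lift of $m(x)$ to define
$$
W_\xi(x)=\Lambda_v(m(x)\xi),\qquad\xi\in\Theta_v.
$$
Then
$$
W_{g\cdot\xi}(x)=W_\xi(g^{-1}xg),\quad W_{u(b)\xi}(x)=\psi(\tr xb)W_\xi(x),\quad W_{\beta*\xi}(x)=\beta(x)W_\xi(x).
$$

\begin{lem}\label{fourier}
Let $\Phi\in C_c^\infty(M(k))$ and $\epsilon=\pm1$. For every sufficiently small $a\in k^\times$ there is a vector $\xi=\beta*\xi_0\in\Theta_v$, with $\supp\beta=1+a\supp\Phi$, such that
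\begin{align*}
W_\xi(x)&=\psi(-\tfrac\epsilon2\tr X^2)\,\Phi(X),\\
W_{\bar u(\epsilon a^2/2)\xi}(x)&=\psi(\tfrac\epsilon2\tr X^2)\,\wh\Phi(-\epsilon X)
\end{align*}
for all topologically unipotent $x=1+aX$.
\end{lem}

\begin{proof}
Put $\Psi(X)=\psi(-\frac\epsilon2\tr X^2)\Phi(X)$, and choose $j\geq1$ with $\supp\check\Psi\subset\varpi^{-j}M(\CO)$. Take $\xi_1$ with $\Lambda_v(\xi_1)=1$. Choose $r\geq2j$ so large that $\xi_1$ is fixed by $m(U)$, where $U=1+\varpi^rM(\CO)$. The vector $\xi_0=\one_U*\xi_1$ has $W_{\xi_0}=\one_U$, and it does not depend on $a$. Let $\beta(1+aX)=\Psi(X)$, so that
$$
\xi=\beta*\xi_0=\int_{M(k)}\check\Psi(B)\psi(-a^{-1}\tr B)\,u(a^{-1}B)\xi_0\,dB.
$$
The first formula holds as soon as $1+a\supp\Phi\subset U$.

Put $c=\epsilon a^2/2$. For $B\in\supp\check\Psi$, put $b=a^{-1}B$ and $D=1+cb=1+\frac\epsilon2aB$. We have
\begin{equation}\label{gauss}
\bar u(c)u(b)=u(bD^{-1})\diag(D^{-1},D)\,\bar u(cD^{-1}).
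\end{equation}
For small $a$, all five factors lie in a conjugate of $1+\varpi\Mat_{2n}(\CO)$ by an element $m(z)$ with $z$ scalar. This is a pro-$p$ group, so \eqref{gauss} holds in the cover. As $a\to0$, the last two factors tend to the identity uniformly in $B$, and so they fix $\xi_0$. Hence, for small $a$,
$$
W_{\bar u(c)\xi}(x)=\one_U(x)\int_{M(k)}\check\Psi(B)\,\psi\bigl(a^{-1}\tr(xBD^{-1}-B)\bigr)\,dB.
$$
For $x=1+aX$ we have the identity
$$
a^{-1}(xBD^{-1}-B)=XB-\tfrac\epsilon2B^2+\tfrac a4B^3D^{-1}-\tfrac\epsilon2(x-1)B^2D^{-1}.
$$
The third term on the right is integral when $a$ is small. The fourth is integral when $x\in U$, because $r\geq2j$. So for $x\in U$ the integral equals
\begin{align*}
\int_{M(k)}\check\Psi(B)\psi\bigl(\tr(XB-\tfrac\epsilon2B^2)\bigr)\,dB
&=\int_{M(k)}\Psi(X')\psi\bigl(\tfrac\epsilon2\tr(X-X')^2\bigr)\,dX'\\
&=\psi(\tfrac\epsilon2\tr X^2)\,\wh\Phi(-\epsilon X).
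\end{align*}
The first equality is Weil's formula for the Fourier transform of a character of second degree \cite{We64}. The Weil index is $1$, since $p$ is odd and $M(\CO)$ is self-dual. Finally, when $a$ is small, $\wh\Phi(-\epsilon X)$ vanishes for $x\notin U$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

Assume, for a contradiction, that $L(s_0,\chi_\gamma)=0$ for every pair $(K,\gamma)$ satisfying conditions (1) and (2) of the theorem.

We choose $\psi$ so that $\psi_v$ is as in Section 3 for all $v\in V$. For $v\in V$, choose $Y_v\in M(\CO_v)$ whose reduction is regular, with characteristic polynomial of factorization type $\underline p_v$. Let $a\in F^\times$ be sufficiently small at all $v\in V$, and put $c=-a^2/2$. We apply Lemma \ref{fourier} to $\Phi_{Y_v}$ with $\epsilon=-1$, and to $\one_{\CE_v}$ with $\epsilon=1$. This gives vectors $\alpha_v$ and $\eta_v$ in $\Theta_v$ such that, for topologically unipotent $x=1+aX$,
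\begin{align}
W_{\bar u(c)\alpha_v}(x)&=\psi_v(-\tfrac12\tr X^2)\,\wh\Phi_{Y_v}(X),\label{W1}\\
W_{\eta_v}(x)&=\psi_v(-\tfrac12\tr X^2)\,\one_{\CE_v}(X),\label{W2}\\
W_{\bar u(-c)\eta_v}(x)&=\psi_v(\tfrac12\tr X^2)\,\wh\one_{\CE_v}(X).\label{W3}
\end{align}
By Lemma \ref{lem2}, for each $v\in V$ there is a nonempty bounded open set $D_v$ of regular diagonal matrices on which $J(X,e,\wh\one_{\CE_v},s_0)\neq0$. These sets do not depend on $a$, and we take $a$ so small that $aD_v\subset\varpi_vM(\CO_v)$.

Write $\Theta=(\otimes_{v\in V}\Theta_v)\otimes\Theta^V$, and put $\alpha=\otimes\alpha_v$ and $\eta=\otimes\eta_v$. If $\gamma\in G(F)$ is topologically unipotent at every $v\in V$, then Theorem \ref{known} gives a nonzero linear form $\ell_\gamma$ on $\Theta^V$ such that
\begin{equation}\label{factor}
a_\gamma\bigl(g\cdot((\otimes\xi_v)\otimes\xi)\bigr)=\ell_\gamma(g^V\cdot\xi)\prod_{v\in V}W_{\xi_v}(g_v^{-1}\gamma g_v).
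\end{equation}

For $v\in S$, let $\Omega_v$ be the set of regular $x\in G(F_v)$ such that $(F_v[x],x)$ is a pair equivalent to $(K_0,\gamma_0)$ over $F_v$. It is open and stable under conjugation. Let $\CX\subset\Theta^V$ be the set of vectors $(\otimes_{v\in S}\beta_v)*\xi'$, with $\xi'\in\Theta^V$ and $\beta_v\in C_c^\infty(\Omega_v)$. We only use Schwartz functions $\phi=\otimes\phi_v$ with $\phi_v=\one_{\CO_v^n}$ for $v\in V$. Finally, let $\Gamma$ be the set of $\gamma\in G(F)$ of square determinant such that $(\gamma-1)/a$ is $G(F_v)$-conjugate to an element of $\CE_v$ for every $v\in V$. The elements of $\Gamma$ are elliptic.

The proof consists of three steps.

\medskip
\noindent\textbf{Step (1).} For all $\gamma\in\Gamma$, $\xi\in\CX$ and $\phi$, we have $I_\gamma(\bar u(c)(\alpha\otimes\xi),\phi,s_0)=0$.

\medskip
\noindent\textbf{Step (2).} For $\xi\in\CX$ put $\theta_\xi=(\bar u(-c)\eta)\otimes\xi$. Then $k_{\theta_\xi}$ is rapidly decreasing, and $I(\theta_\xi,\phi,s_0)=0$ for all $\phi$.

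\medskip
\noindent\textbf{Step (3).} There are $\xi\in\CX$ and $\phi$ with $I(\theta_\xi,\phi,s_0)\neq0$.

\medskip
Steps (2) and (3) contradict each other, and so the three steps prove the theorem.

\subsection{Proof of Step (1)}
Suppose that $a_{\gamma'}(g\cdot(\alpha\otimes\xi))\neq0$ for some $g$. By \eqref{cut}, the matrix $\gamma'$ lies in $\Omega_v$ for $v\in S$, and for $v\in V$ it is conjugate to an element of $1+a\supp\Phi_{Y_v}$. Since some $\underline p_v$ equals $[n]$, the vector $\alpha\otimes\xi$ is elliptic. Moreover, if $\det\gamma'$ is a square, then $(F[\gamma'],\gamma')$ satisfies (1) and (2) of Theorem \ref{main2}. By our assumption, \eqref{expand} and Lemma \ref{hecke}(2),
\begin{equation}\label{zero1}
I(\alpha\otimes\xi,\phi,s_0)=0\qquad\text{for all }\xi\in\CX\text{ and all }\phi.
\end{equation}

Now fix $\gamma\in\Gamma$, with characteristic polynomial $f$, and put $\theta=\bar u(c)(\alpha\otimes\xi)$. The field $F[\gamma]$ is totally and tamely ramified at each $v\in V$, so a generator of an inertia group acts on the roots of $f$ as an $n$-cycle. By Chebotarev's theorem there is a finite place $w\notin S\cup V$ at which $f$ is irreducible. Let $U_1\supset U_2\supset\cdots$ be compact open sets of monic irreducible polynomials of degree $n$ over $F_w$, with intersection $\{f\}$. Choose a lattice $L\subset M(F_w)$ such that $u(L)$ fixes $\theta$. Let $\beta_j$ be the characteristic function of the set of matrices in $L^*$ whose characteristic polynomial lies in $U_j$.

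By \eqref{cut} and \eqref{lattice}, the coefficient $a_{\gamma'}(g\cdot(\beta_j*\theta))$ equals $a_{\gamma'}(g\cdot\theta)$ if the characteristic polynomial $f_{\gamma'}$ of $\gamma'$ lies in $U_j$, and it is zero otherwise. So $\beta_j*\theta$ is elliptic, and
\begin{equation}\label{isolate}
I(\beta_j*\theta,\phi,s_0)=\sum_{\gamma'\colon f_{\gamma'}\in U_j}I_{\gamma'}(\theta,\phi,s_0).
\end{equation}
On the other hand $\bar u(-c)(\beta_j*\theta)=\alpha\otimes\xi_j$, where $\xi_j$ is obtained from $\xi$ by an operator at the place $w$ alone. Thus $\xi_j\in\CX$, and the left side of \eqref{isolate} vanishes by \eqref{inv} and \eqref{zero1}. The sum $\sum_{\gamma'}|I_{\gamma'}(\theta,\phi,s_0)|$ is finite, and an elliptic class is determined by its characteristic polynomial. Letting $j\to\infty$, we get $I_\gamma(\theta,\phi,s_0)=0$. \qed

\subsection{Proof of Step (2)}
Let $\gamma\in\Gamma$, put $X=(\gamma-1)/a$, and fix a nonzero $e\in F^n$. The vectors
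$$
\theta=(\bar u(c)\alpha)\otimes(\bar u(c)\xi)\qquad\text{and}\qquad\theta'=\eta\otimes(\bar u(c)\xi)
$$
have the same component outside $V$. By Lemma \ref{hecke}(1), together with \eqref{factor}, \eqref{W1} and \eqref{W2},
$$
I_\gamma(\theta',\phi,s)\prod_{v\in V}J(X,e,\wh\Phi_{Y_v},s)=I_\gamma(\theta,\phi,s)\prod_{v\in V}J(X,e,\one_{\CE_v},s)
$$
for $\re s>1$. By analytic continuation this holds for all $s\neq1$ with $\re s>0$. At $s_0$ the right side vanishes by Step (1), and the product on the left is nonzero by Lemma \ref{lem1}. Hence $I_\gamma(\theta',\phi,s_0)=0$ for every $\gamma\in\Gamma$.

By \eqref{cut} and the construction of $\eta$, the vector $\theta'$ is elliptic, and only classes in $\Gamma$ contribute to its expansion \eqref{expand}. So $k_{\theta'}$ is rapidly decreasing and $I(\theta',\phi,s_0)=0$. Since $\theta_\xi=\bar u(-c)\theta'$, we have $k_{\theta_\xi}=k_{\theta'}$ by \eqref{inv}. \qed

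\subsection{Proof of Step (3)}
For $v\in V$, identify $K_0\otimes F_v$ with the algebra of diagonal matrices. The set $1+aD_v$ is open and consists of squares, and $\gamma_0$ is a square at $v$. By weak approximation there is $\gamma\in\gamma_0K_0^{\times2}$ which lies in $1+aD_v$ for all $v\in V$. Its conjugates are distinct, so $F[\gamma]=K_0$. We regard $K_0$ as a subalgebra of $M(F)$ by its regular representation, and we choose a cyclic vector $e\in F^n$ for $\gamma$. Then $\chi_\gamma=\chi_{\gamma_0}$, the determinant of $\gamma$ is a square, and $\gamma\in\Omega_v$ for $v\in S$. With $X=(\gamma-1)/a$ we have
\begin{equation}\label{nonzero}
J(X,e,\wh\one_{\CE_v},s_0)\neq0,\qquad v\in V.
\end{equation}

Choose $\xi_0\in\Theta^V$ with $\ell_\gamma(\xi_0)=1$. Let $T\supset S$ be a finite set of places, disjoint from $V$, which is so large that the following hold outside $T\cup V$:
\begin{itemize}
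\item the residue characteristics are odd, and $\psi$ is unramified;
\item $\xi_0$ is fixed by $\prod_vu(M(\CO_v))$ and by the action of $\prod_vG(\CO_v)$;
\item $\gamma\in G(\CO_v)$ has regular reduction, and $e\,\CO_v[\gamma]=\CO_v^n$.
\end{itemize}
Take $\phi_v=\one_{\CO_v^n}$ for $v\notin T$. For $v\in T$, take nonnegative smooth functions $\beta_v$ and $\phi_v$ supported in small neighborhoods of $\gamma$ and $e$, with $\beta_v(\gamma)\phi_v(e)>0$. Put $\beta_T=\otimes_{v\in T}\beta_v$ and $\xi=\beta_T*\xi_0$. If the neighborhoods are small enough, then $\xi\in\CX$, and the following two statements hold.

First, if $a_{\gamma'}(g\cdot\theta_\xi)\neq0$, then $\gamma'$ has the same characteristic polynomial $f$ as $\gamma$. Indeed, by \eqref{cut} and \eqref{lattice} the characteristic polynomial of $\gamma'$ lies in a fixed compact set of adelic polynomials, and hence in a fixed finite set. Shrinking the support of $\beta_T$ leaves only $f$. If in addition $\phi(e'g)\neq0$, then $e'$ is cyclic for $\gamma'$, because cyclicity is an open condition at any place of $T$. Such pairs $(\gamma',e')$ form one free orbit of $G(F)$, namely the set of all $(\delta^{-1}\gamma\delta,e\delta)$.

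Secondly, the integral
$$
Z_T(s)=\int_{G(F_T)}\ell_\gamma(g\cdot\xi_0)\,\beta_T(g^{-1}\gamma g)\,\phi_T(eg)\,|\det g|^s\,dg
$$
is entire, and $Z_T(s_0)\neq0$. Indeed, $g\mapsto(g^{-1}\gamma g,eg)$ is a homeomorphism from $G(F_T)$ onto the set of cyclic pairs with characteristic polynomial $f$. So the integrand is supported in a small neighborhood of the identity, on which $\ell_\gamma(g\cdot\xi_0)|\det g|^{s_0}$ is close to $1$.

By Step (2), the integral $I(\theta_\xi,\phi,s)$ is defined. For $\re s>1$ we unfold the Eisenstein series, and use \eqref{kernel}, \eqref{conj} and the first statement, to get
\begin{align}
I(\theta_\xi,\phi,s)&=\int_{G(F)\backslash G(\BA)}k_{\theta_\xi}(g)\sum_{e'\neq0}\phi(e'g)|\det g|^s\,dg\notag\\
&=\int_{G(\BA)}a_\gamma(g\cdot\theta_\xi)\phi(eg)|\det g|^s\,dg.\label{last}
\end{align}
The second equality requires the absolute convergence of \eqref{last}. This follows from the computation below, applied to absolute values.

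Let $v\notin T\cup V$. By \eqref{lattice} the integrand vanishes unless $g_v^{-1}\gamma g_v$ is integral. Since $\CO_v[\gamma]$ is the maximal order of $F_v[\gamma]$, this means that $g_v\in t_vG(\CO_v)$ with $t_v\in F_v[\gamma]^\times$. The factor $\phi_v(eg_v)$ then requires $t_v\in\CO_v[\gamma]$. By \eqref{equiv}, integration over these places therefore produces the Dirichlet series of the partial $L$-function $L^{T\cup V}(s,\chi_\gamma)$. Using \eqref{factor} and \eqref{W3} at the places of $V$, and \eqref{cut} at the places of $T$, we find that
$$
I(\theta_\xi,\phi,s)=\kappa\,L^{T\cup V}(s,\chi_{\gamma_0})\,Z_T(s)\prod_{v\in V}J(X,e,\wh\one_{\CE_v},s),
$$
with a constant $\kappa\neq0$. Both sides are holomorphic for $\re s>0$, $s\neq1$, so the identity holds at $s_0$. The omitted Euler factors have no zeros or poles in $\re s>0$, and so $L^{T\cup V}(s_0,\chi_{\gamma_0})\neq0$ by hypothesis. With \eqref{nonzero} and $Z_T(s_0)\neq0$, this gives $I(\theta_\xi,\phi,s_0)\neq0$.

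This proves Step (3), and with it Theorems \ref{main2} and \ref{main1}. \qed

\end{document}
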